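\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\osc}{osc}
\newcommand{\bangle}[1]{\langle #1 \rangle}

\title[Stable anisotropic minimal hypersurfaces]{Stable anisotropic minimal hypersurfaces\\ in $\bR^{n+1}$ for $n\le 6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete, two-sided, stable anisotropic minimal hypersurface immersed in $\bR^{n+1}$, $2\le n\le 6$, is flat if the integrand is $C^2$-close to the area integrand. This range of dimensions is optimal. In $\bR^3$, $\bR^4$ and $\bR^5$ it suffices that the integrand be $C^0$-close, in terms of an arbitrary bound on its ellipticity. We also prove Euclidean volume growth in $\bR^5$ and $\bR^6$ for ellipticity ratios less than $16/9$ and at most $11/10$, in place of the known $23/20$ and $1001/1000$, and we show that it can fail for general integrands.
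\end{abstract}
\maketitle

\section{Introduction}
The stable Bernstein problem is to decide whether hyperplanes are the only complete, two-sided, stable minimal hypersurfaces of $\bR^{n+1}$. They are not when $n\ge7$, by Bombieri--De Giorgi--Giusti \cite{BDG}. The positive answer for $n=2$ is due to do Carmo--Peng, Fischer-Colbrie--Schoen and Pogorelov \cite{dCP,FCS,Pog}, and Schoen--Simon--Yau \cite{SSY} treated $n\le5$ assuming Euclidean volume growth. Without that assumption, the cases $n=3,4,5$ were settled by Chodosh--Li \cite{CL1}, Chodosh--Li--Minter--Stryker \cite{CLMS} and Mazet \cite{Maz}. The case $n=6$ is proved in a recent preprint of Hong--Li--Wang \cite{HLW2}.

Let $F$ be a positive, $1$-homogeneous $C^3$ function on $\bR^{n+1}\setminus\{0\}$. For a two-sided immersion $X:M^n\to\bR^{n+1}$ with unit normal $\nu$, put
$$\cA_F(M)=\int_M F(\nu)\,d\mu .$$
The immersion is \emph{$F$-minimal} if the first variation of $\cA_F$ vanishes along all compactly supported variations, and \emph{stable} if the second variation is also nonnegative. Immersions are smooth, connected and without boundary, and $B_R(o)$ denotes an intrinsic ball. We measure ellipticity by a number $\Lambda\ge1$ such that
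\begin{equation}\label{pinch}
|v|^2\le D^2F(z)(v,v)\le\Lambda|v|^2\qquad\text{for all } z\in\bS^n,\ v\perp z .
\end{equation}
After multiplication by a constant, every elliptic integrand satisfies \eqref{pinch} for some $\Lambda$.

For general $F$, Mooney--Yang \cite{MY} constructed smooth non-flat minimizers in every dimension $n\ge3$. For $F$ near the area integrand, entire $F$-minimal graphs with $n\le7$ are flat, by Simon \cite{Simon} under $C^3$-closeness and by Chen--Lan \cite{ChLan} under $C^2$-closeness. For stable immersions, Lin \cite{Lin} proved flatness in $\bR^3$ under $C^2$-closeness. Winklmann \cite{Win} proved it for $n\le5$ under $C^4$-closeness and Euclidean volume growth. The growth hypothesis was removed by Chodosh--Li for $n=3$ and by Li--Xia for $n=4,5$, as follows.

\begin{theo}[\cite{CL2,LX}]\label{known}
Suppose \eqref{pinch} holds with $(n,\Lambda)$ equal to $(3,\sqrt2)$, $(4,\frac{23}{20})$ or $(5,\frac{1001}{1000})$. Then complete, two-sided, stable $F$-minimal immersions (simply connected, if $n=3$) have Euclidean volume growth. They are flat if $F$ is sufficiently $C^4$-close to the area integrand.
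\end{theo}

We improve both conclusions. First, volume growth holds in much larger ranges.

\begin{theo}\label{volume}
Suppose $F$ satisfies \eqref{pinch}, where
\begin{equation}\label{range}
\Lambda<3\ \text{ if } n=3,\qquad \Lambda<\tfrac{16}{9}\ \text{ if } n=4,\qquad \Lambda\le\tfrac{11}{10}\ \text{ if } n=5 .
\end{equation}
Then every complete, two-sided, stable $F$-minimal immersion $M^n\to\bR^{n+1}$ has one end, and
$$\Vol(B_R(o))\le C(F)R^n\qquad\text{for all } o\in M,\ R>0 .$$
\end{theo}

Thus the admissible excess $\Lambda-1$ grows from $\frac3{20}$ to any number below $\frac79$ in $\bR^5$, and from $\frac1{1000}$ to $\frac1{10}$ in $\bR^6$. Second, flatness holds up to $\bR^7$, with no control on third or fourth derivatives of $F$. For $n\le4$ even the second derivatives need not be close to those of the area integrand.

\begin{theo}\label{flat}
There is a constant $\Lambda_6>1$ with the following property. Let $2\le n\le6$, and let $\Lambda\ge1$ satisfy
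\begin{equation}\label{range2}
\Lambda<\infty\ \text{ if } n\le4,\qquad \Lambda\le\tfrac{11}{10}\ \text{ if } n=5,\qquad \Lambda\le\Lambda_6\ \text{ if } n=6 .
\end{equation}
Then there is $\sigma=\sigma(n,\Lambda)>0$ such that, if $F$ satisfies \eqref{pinch} and $\osc_{\bS^n}F\le\sigma$, every complete, two-sided, stable $F$-minimal immersion $M^n\to\bR^{n+1}$ is flat.
\end{theo}

\begin{coro}\label{C2}
For $2\le n\le6$ there is $\epsilon_n>0$ such that \eqref{pinch} with $\Lambda=1+\epsilon_n$ alone forces every complete, two-sided, stable $F$-minimal immersion $M^n\to\bR^{n+1}$ to be flat.
\end{coro}

The corollary is false for $n\ge7$, already for the area. Some bound on $\Lambda$ is also necessary in Theorem \ref{volume}. The following observation about the examples of \cite{MY} answers \cite[Question 2]{CL2} in the negative for $n\ge3$.

\begin{prop}\label{example}
For every $n\ge3$ there are an analytic elliptic integrand $F$ and a complete, two-sided, stable $F$-minimal immersion $M^n\to\bR^{n+1}$ with $\Vol(B_R(o))\ge cR^{n+1}$ for some $o\in M$, some $c>0$ and all $R>0$.
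\end{prop}

Some questions remain. The constants $\sigma$, $\Lambda_6$ and $\epsilon_n$ come from compactness and are not explicit, and we do not claim that \eqref{range} is optimal. We have not been able to prove Theorem \ref{flat} for all $\Lambda$ when $n=5,6$. The case $n=6$ relies on \cite{HLW2}; nothing else in the paper does.

Let us describe the proofs. Theorem \ref{volume} follows the scheme of \cite{CL2,CLMS,Maz,LX}. One encloses a ball by a $\mu$-bubble in the sense of Gromov \cite{Gro} and bounds its area by the comparison theorem of Antonelli--Xu \cite{AX}. For \emph{minimal} hypersurfaces satisfying $\delta\int|A|^2\varphi^2\le\int|\nabla\varphi|^2$, this scheme has been developed in \cite{HLW1,CW,Ran}, where $\delta>(n-2)/n$ is reached for $n=3,4$. For $n=5$, the range $\delta>21/22$ is treated in \cite{CW} and $\delta\ge0.811$ is announced in \cite[Remark 1.11]{HLW1}. In the anisotropic case the mean curvature $H$ does not vanish, and two changes produce our gain. We keep the exact Jacobi potential, which compensates for $H$. We also replace the Gulliver--Lawson conformal metric \cite{GL} by three independent powers of the distance. For other anisotropic one-end theorems, see Pontuale \cite{Pon}.

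Theorem \ref{flat} is proved by blow-up. The difficulty is that $D^2F$ need not converge, so the limiting minimal hypersurface is not obviously stable. We show that it satisfies a stability inequality with an error involving only derivatives along $\ker A$. If $\det A\not\equiv0$, the limit is therefore stable. If $\det A\equiv0$ and $n\le4$, we split off a line. This splitting argument does not handle second fundamental forms of rank four, which is the reason for the restrictions when $n=5,6$.

\section{Preliminaries}
Write $A=d\nu$, $H=\tr A$, $\Psi=D^2F(\nu)|_{TM}$ and $q=\tr(\Psi A^2)$. By the variation formulas in \cite[Appendix A]{CL2}, $M$ is $F$-minimal if and only if $\tr(\Psi A)=0$. It is then stable if and only if $\int q\varphi^2\le\int\bangle{\Psi\nabla\varphi,\nabla\varphi}$ for all $\varphi\in C^1_c(M)$. Under \eqref{pinch}, stability implies
\begin{equation}\label{weak}
\int_M q\,\varphi^2\le\Lambda\int_M|\nabla\varphi|^2\qquad\text{for all }\varphi\in C_c^1(M).
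\end{equation}
We call $M$ \emph{$\Lambda$-admissible} if it is complete, two-sided, $F$-minimal for some $F$ satisfying \eqref{pinch}, and satisfies \eqref{weak}. We shall prove Theorem \ref{volume} for all such $M$.

An admissible $M$ is noncompact, since $A$ is nowhere definite. By \cite[Theorem 1]{FCS}, \eqref{weak} is equivalent to the existence of a positive solution of $\Lambda\Delta u+qu=0$. Hence admissibility passes to the universal cover. It is also invariant under dilations.

\begin{prop}[\cite{CL2}]\label{isop}
If $D$ is a bounded smooth domain in an $F$-minimal hypersurface, then
$$\Vol(D)\le C(F)\max_{\partial D}|X|\cdot\Vol(\partial D).$$
\end{prop}
\begin{proof}
The tangent field $F(\nu)X^\top-\bangle{X,\nu}DF(\nu)^\top$ has divergence $nF(\nu)-\bangle{X,\nu}\tr(\Psi A)=nF(\nu)$. Integrate over $D$.
\end{proof}

The next lemma takes the place of the estimate for $H^2/|A|^2$ in \cite{LX}. The constant in (ii) is the same as for minimal hypersurfaces.

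\begin{lemm}\label{algebra}
Let $M$ be $F$-minimal, with $F$ satisfying \eqref{pinch}.
\begin{enumerate}
\item[(i)] We have $q\ge|A|^2$ and $H^2\le(n-1)(\Lambda-1)(q-|A|^2)$.
\item[(ii)] If $(n-2)(\Lambda-1)\le4$, then $\Ric_M\ge-\frac{n-1}{n}\,q$.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $\kappa_i$ be the principal curvatures, with directions $e_i$, and put $a_i=\bangle{\Psi e_i,e_i}\in[1,\Lambda]$. Since $\sum a_i\kappa_i=0$,
$$H=-\sum(a_i-1)\kappa_i,\qquad q-|A|^2=\sum(a_i-1)\kappa_i^2\ge0 .$$
Both claims are unchanged if all the $\kappa_i$ change sign.

(i) We may assume $H>0$. Then at most $n-1$ of the $\kappa_i$ are negative, and $H\le\sum_{\kappa_i<0}(a_i-1)|\kappa_i|$. Apply the Cauchy--Schwarz inequality.

(ii) The Ricci tensor is diagonal in the frame $e_i$, so it suffices to consider $e_1$. We may assume $\kappa_1\ge0$. Put $D=(\kappa_1-H)/(n-1)$, so that $\Ric_M(e_1,e_1)=-(n-1)\kappa_1D$. We may assume $D>0$, and we must show that
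$$q-n\kappa_1D=\sum_{i}(a_i-1)\kappa_i^2+\sum_{i\ge2}(\kappa_i+D)^2+(\kappa_1-D)H$$
is nonnegative. The last term equals $(\kappa_1-D)(\kappa_1-(n-1)D)$, so it is negative only if $D<\kappa_1<(n-1)D$. In that case $0<\kappa_1-D\le\min\{\kappa_1,(n-2)D\}$, and therefore
\begin{align*}
-(\kappa_1-D)H&\le(\kappa_1-D)\sum_{\kappa_i>0}(a_i-1)\kappa_i\\
&\le(a_1-1)\kappa_1^2+\sum_{i\ge2,\ \kappa_i>0}4D\kappa_i
\le(a_1-1)\kappa_1^2+\sum_{i\ge2}(\kappa_i+D)^2.\qedhere
\end{align*}
\end{proof}

\section{One-endedness of admissible hypersurfaces}
Let $\lambda_{\Ric}$ denote the least eigenvalue of the Ricci tensor. We use the following spectral splitting theorem.

\begin{theo}[\cite{APX,CMMR}]\label{split}
Let $M^n$ be complete with at least two ends, and let $0<\gamma<\frac4{n-1}$. If $\int(\gamma|\nabla\varphi|^2+\lambda_{\Ric}\varphi^2)\ge0$ for all $\varphi\in C_c^1(M)$, then $M$ is isometric to $\bR\times N$ with $N$ compact.
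\end{theo}

\begin{prop}\label{oneend}
If \eqref{range} holds, then every $\Lambda$-admissible $M$ has one end.
\end{prop}
\begin{proof}
By Lemma \ref{algebra}(ii) and \eqref{weak}, the integral hypothesis of Theorem \ref{split} holds with $\gamma=\frac{n-1}n\Lambda$. By \eqref{range}, $\gamma<\frac4{n-1}$. If $M$ had at least two ends, it would split as $\bR\times N$ with $N$ compact. Cutoffs in the $\bR$ factor, inserted in \eqref{weak}, would then give $q\equiv0$. So $M$ would be a hyperplane, which has one end.
\end{proof}

\section{Conformal weights and three quadratic forms}
In this section and the next, $M$ is $\Lambda$-admissible, \eqref{range} holds, and $m=n-1$. Fix $o\in M$ and translate so that $X(o)=0$. Put
$$r=\sqrt{1+|X|^2},\qquad t=\log r,\qquad \xi=\nabla r,\qquad s=\bangle{X,\nu}/r .$$
Since $\nabla^2(r^2/2)=g-\bangle{X,\nu}A$, we have
\begin{equation}\label{hess}
r^2\nabla^2t=g-s\,rA-2\,\xi\otimes\xi,\qquad s^2+|\xi|^2+r^{-2}=1 .
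\end{equation}

We fix the following constants.
$$
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|cccccccc|cccc}
n&\bar\Lambda&\lambda&k&\alpha&\mu&\beta&c&d&a&b&p&K\\ \hline
3&3&0&2&1&0&-\frac12&0&0&\frac23&0&0&\frac32\\
4&\frac{16}9&0&\frac{16}9&1&\frac12&k-3&1&2&1&1&-1&10-4k\\
5&\frac{11}{10}&\frac52&\frac98&\frac{15}{16}&\frac{32}{45}&-\frac{53}{48}&\frac23&\frac53&\frac{45}{44}&\frac54&-\frac{25}{24}&\frac{125}{48}
\end{array}
$$
The last four columns are given by
$$a=k/\bar\Lambda,\qquad b=(m-2)\alpha c,\qquad p=\alpha c-d,\qquad K=-n\beta+mp+b .$$
For $n=4,5$ we have $\frac1{\alpha\mu}=\frac{m-1}{m-2}$.

By Lemma \ref{algebra}(i), the smooth function $W=(|A|^2+\lambda H^2)/\bar\Lambda$ is at most $q/\Lambda$. By \eqref{weak} and \cite{FCS}, there is a smooth $u>0$ with $\Delta u+Wu=0$. Our weight is $e^f$, where $f=k\log u+\beta t$. It satisfies
\begin{equation}\label{feq}
-\Delta f=a(|A|^2+\lambda H^2)+\tfrac1k|\nabla f-\beta\nabla t|^2-\beta\Delta t .
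\end{equation}

The curvature computation in Section 5 leads to three quadratic forms. With the abbreviations $S=x_1+x_2+x_3$ and $L=y_1+y_2$, they are
\begin{align*}
Q_1(x_1,x_2,x_3,s)&=a\Big(x_1^2+x_2^2+\frac{x_3^2}{n-2}+\lambda S^2\Big)+x_1(x_2+x_3)+\alpha x_2x_3\\
&\qquad+s\big((\beta-p)S+px_1-bx_2\big)+Ks^2,\\
Q_2(y_1,y_2,\zeta)&=y_1^2+\alpha y_1y_2+\frac{y_2^2}{n-2}-\frac k4(L-\zeta)^2+(\beta-1-p)L\zeta-by_1\zeta+(K+\beta)\zeta^2,\\
Q_3(P,Z)&=c_1|P|^2+c_2\bangle{P,Z}+c_3|Z|^2 .
\end{align*}
Here $P$ and $Z$ are vectors, and
$$c_1=1-\tfrac k4-\mu,\quad c_2=(m-2)c-\beta-2\mu d,\quad c_3=K+2(\beta-p)+(m-2)cd-\mu d^2-2b .$$

\begin{lemm}\label{forms}
The forms $Q_1$, $Q_2$, $Q_3$ are positive definite, and $K>0$.
\end{lemm}
\begin{proof}
The table shows that $K>0$. For $Q_3$ we need $c_1>0$ and $c_2^2<4c_1c_3$.

\textbf{Case $n=3$.} Here $c_1=c_2=c_3=\frac12$, and
\begin{align*}
Q_1&=\tfrac16(x_1^2+x_2^2+x_3^2)+\tfrac12\big(S-\tfrac s2\big)^2+\tfrac{11}8s^2,\\
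Q_2&=\tfrac14\big((y_1-y_2)^2+(L-\zeta)^2+\zeta^2\big).
\end{align*}

\textbf{Case $n=4$.} Here $(c_1,c_2,c_3)=(2-k)(\frac14,1,2)$, and
\begin{align*}
Q_1&=\tfrac12\big((x_1-s)^2+(x_2-s)^2+(S-(2-k)s)^2\big)+\big(9-4k-\tfrac12(2-k)^2\big)s^2,\\
Q_2&=\tfrac12(y_1-\zeta)^2+\tfrac{2-k}4(L-3\zeta)^2+(2-k)\zeta^2 .
\end{align*}
All coefficients are positive for $k=\frac{16}9$.

\textbf{Case $n=5$.} Here $(c_1,c_2,c_3)=(\frac{11}{1440},\frac{29}{432},\frac{293}{1296})$, so $c_2^2<0.005<4c_1c_3$. The matrix of $352\,Q_1$ in the variables $(x_1,x_2,S,s/3)$, and that of $96\,Q_2$ in the variables $(y_1,y_2,\zeta)$, are
$$
\begin{pmatrix}
128&-45&56&-550\\
-45&150&45&-660\\
56&45&1020&-33\\
-550&-660&-33&8250
\end{pmatrix},
\qquad
\begin{pmatrix}
69&18&-84\\
18&5&-24\\
-84&-24&117
\end{pmatrix}.
$$
The leading principal minors of the first are $128$, $17175$, $16562100$ and $1028973825$. Those of the second are $69$, $21$ and $9$.
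\end{proof}

Define also
$$Q_0=\tfrac1k\Big(\hat h-L-\beta\zeta+\tfrac k2(L-\zeta)\Big)^2 .$$
Then $Q_0+Q_2$ is positive definite in $(y_1,y_2,\zeta,\hat h)$. Consequently there is $\kappa=\kappa(n)>0$ such that
\begin{equation}\label{kappa}
Q_0+Q_1+Q_2+Q_3+Kr^{-2}\ge2\kappa(1+\hat h^2)\quad\text{whenever}\quad s^2+\zeta^2+|Z|^2+r^{-2}=1 .
\end{equation}

\section{$\mu$-bubbles and proof of Theorem \ref{volume}}

\subsection{Weighted $\mu$-bubbles}
Choose a smooth function $\varrho$ on $M$ with $|\varrho-\dist(o,\cdot)|\le\frac12$ and $|\nabla\varrho|\le2$. Take regular values $\varrho_0\in[2,3]$ and $\varrho_1\in[\varrho_0e^{4\pi/\kappa},2\varrho_0e^{4\pi/\kappa}]$. On the band $\{\varrho_0<\varrho<\varrho_1\}$ put
$$\hat h=\cot\Big(\pi\,\frac{\log(\varrho/\varrho_0)}{\log(\varrho_1/\varrho_0)}\Big),\qquad h=\hat h/r .$$
On this band $r\le2\varrho$, so
\begin{equation}\label{hgrad}
1\le r\le C(n),\qquad r|\nabla\hat h|\le\kappa(1+\hat h^2).
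\end{equation}

Let $\Omega_0$ be an intermediate regular sublevel set of $\varrho$. Consider the functional
$$\Omega\longmapsto\int_{\partial^*\Omega}e^f-\int_M(\chi_\Omega-\chi_{\Omega_0})\,he^f$$
on sets of finite perimeter whose symmetric difference with $\Omega_0$ is compactly contained in the band. Since $h\to+\infty$ at $\varrho=\varrho_0$ and $h\to-\infty$ at $\varrho=\varrho_1$, the level sets near the two edges are barriers. As $n\le7$, there is a minimizer $\Omega$ with smooth boundary; see \cite[Section 3]{CL3}. It satisfies $B_1(o)\subset\Omega\subset B_{C(n)}(o)$.

Let $\Sigma$ be a component of $\partial\Omega$, with outer normal $\eta$, second fundamental form $B=\nabla\eta$ and mean curvature $H_\Sigma$. The subscript $\eta$ denotes a normal derivative. For the rest of this section, $\nabla$ and $\Delta$ without subscripts refer to $\Sigma$. The first variation gives
$$H_\Sigma+f_\eta=h.$$
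The second variation is nonnegative, so its first eigenfunction $v>0$ satisfies
$$-\Delta v-\bangle{\nabla f,\nabla v}\ge\big(|B|^2+\Ric_M(\eta,\eta)-\nabla_M^2f(\eta,\eta)+h_\eta\big)v .$$
Put $\tau=\log v+f$. Since $\nabla_M^2f(\eta,\eta)=\Delta_Mf-\Delta f-H_\Sigma f_\eta$, this becomes
$$-\Delta\tau\ge|\nabla\tau|^2-\bangle{\nabla f,\nabla\tau}+|B|^2+\Ric_M(\eta,\eta)-\Delta_Mf+H_\Sigma f_\eta+h_\eta .$$
Insert \eqref{feq} and complete the square in $\nabla f-\beta\nabla t$. We obtain
\begin{equation}\label{tau}
\begin{split}
-\Delta\tau\ge{}&\big(1-\tfrac k4\big)|\nabla\tau|^2-\beta\bangle{\nabla t,\nabla\tau}+|B|^2+\Ric_M(\eta,\eta)+a(|A|^2+\lambda H^2)\\
&-\beta\Delta_Mt+H_\Sigma f_\eta+\tfrac1k(f_\eta-\beta t_\eta)^2+h_\eta .
\end{split}
\end{equation}

\subsection{Area estimates for $\mu$-bubbles}
We need the following spectral volume comparison.

\begin{theo}[{\cite[Theorem 1]{AX}}]\label{AXthm}
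Let $\Sigma^m$ be closed and connected, with $m\ge3$. Let $0\le\theta\le\frac{m-1}{m-2}$ and $\gamma>0$. If some smooth $\omega>0$ satisfies $\theta\Delta\omega\le(\lambda_{\Ric}-(m-1)\gamma)\omega$, then the universal cover of $\Sigma$, and hence $\Sigma$ itself, has volume at most $\gamma^{-m/2}\Vol(\bS^m)$.
\end{theo}

\begin{prop}\label{area}
Each component $\Sigma$ of $\partial\Omega$ satisfies $\Vol(\Sigma)\le C(n)$.
\end{prop}
\begin{proof}
Give $\Sigma$ the metric $\tilde g=r^{-2c}g$, and put $w=\tau+d\cdot t$. For a $g$-unit vector $e$ tangent to $\Sigma$, define
$$I(e)=-r^{-2c}\big(\tilde\Delta w+\mu|\tilde\nabla w|_{\tilde g}^2\big)+\alpha\Ric_{\tilde g}(e,e).$$
We claim that
\begin{equation}\label{claim}
I(e)\ge\kappa r^{-2}.
\end{equation}

The conformal change formulas are
\begin{align*}
r^{-2c}\tilde\Delta w&=\Delta w-(m-2)c\bangle{\nabla t,\nabla w},\\
\Ric_{\tilde g}(e,e)&=\Ric_\Sigma(e,e)+(m-2)c\nabla^2t(e,e)+c\Delta t+(m-2)c^2(t_e^2-|\nabla t|^2).
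\end{align*}
They give
\begin{equation}\label{I}
\begin{split}
I(e)={}&-\Delta\tau-\mu|\nabla\tau|^2+\big((m-2)c-2\mu d\big)\bangle{\nabla t,\nabla\tau}+\alpha\Ric_\Sigma(e,e)\\
&+p\Delta t+b\nabla^2t(e,e)+\big((m-2)cd-\mu d^2-bc\big)|\nabla t|^2+bc\,t_e^2 .
\end{split}
\end{equation}
Choose an orthonormal frame of $TM$ with $e_1=\eta$ and $e_2=e$, and set
$$x_1=rA_{11},\quad x_2=rA_{22},\quad x_3=r\sum_{j\ge3}A_{jj},\quad y_1=rB(e,e),\quad y_2=rH_\Sigma-y_1,$$
$$\zeta=\bangle{\xi,\eta},\qquad Z=\xi-\zeta\eta,\qquad P=r\nabla\tau .$$
Thus $S=rH$ and $L=rH_\Sigma$. We insert \eqref{tau} into \eqref{I} and collect the terms in three groups.

\emph{Curvature terms.} The Gauss equations for $M$ and $\Sigma$ give
\begin{align*}
\Ric_M(\eta,\eta)+\alpha\Ric_\Sigma(e,e)={}&\sum_{i\ge2}(A_{11}A_{ii}-A_{1i}^2)+\alpha\sum_{j\ge3}(A_{22}A_{jj}-A_{2j}^2)\\
&+\alpha\big(H_\Sigma B(e,e)-|Be|^2\big).
\end{align*}
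Since $2a\ge1\ge\alpha$, the off-diagonal entries are absorbed by $a|A|^2+|B|^2$. By the Cauchy--Schwarz inequality for the remaining diagonal entries,
\begin{multline*}
r^2\big(a(|A|^2+\lambda H^2)+|B|^2+\Ric_M(\eta,\eta)+\alpha\Ric_\Sigma(e,e)\big)\\
\ge a\Big(x_1^2+x_2^2+\frac{x_3^2}{n-2}+\lambda S^2\Big)+x_1(x_2+x_3)+\alpha x_2x_3+y_1^2+\alpha y_1y_2+\frac{y_2^2}{n-2}.
\end{multline*}

\emph{Second derivatives of $t$.} By \eqref{hess} and $\nabla^2t=\nabla_M^2t-t_\eta B$,
\begin{align*}
r^2\Delta_Mt&=n-sS-2\zeta^2-2|Z|^2,\\
r^2\Delta t&=m-s(S-x_1)-2|Z|^2-\zeta L,\\
r^2\nabla^2t(e,e)&=1-sx_2-2\bangle{Z,e}^2-\zeta y_1 .
\end{align*}
These enter with coefficients $-\beta$, $p$ and $b$. Their constant terms add up to $K$, which we write as $K(s^2+\zeta^2+|Z|^2+r^{-2})$. In $r^2I(e)$, the total coefficient of $\bangle{Z,e}^2$ is $-b(2-c)\le0$, so we may replace $\bangle{Z,e}^2$ by $|Z|^2$.

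\emph{Normal derivatives.} We have $rf_\eta=\hat h-L$, $rt_\eta=\zeta$ and $r^2h_\eta=r\hat h_\eta-\hat h\zeta$. Hence
$$r^2\Big(H_\Sigma f_\eta+\tfrac1k(f_\eta-\beta t_\eta)^2+h_\eta\Big)=Q_0-\tfrac k4(L-\zeta)^2+(\beta-1)L\zeta-\beta\zeta^2+r\hat h_\eta .$$

Adding these three groups and the remaining first-order terms gives
$$r^2I(e)\ge Q_0+Q_1+Q_2+Q_3+Kr^{-2}+r\hat h_\eta .$$
Now \eqref{claim} follows from \eqref{kappa} and \eqref{hgrad}.

If $n=3$, then \eqref{claim} reads $-\Delta\tau+K_\Sigma\ge\kappa r^{-2}$, where $K_\Sigma$ is the Gauss curvature. Integration and the Gauss--Bonnet theorem give $\kappa\int_\Sigma r^{-2}\le4\pi$. The area bound follows because $r\le C(n)$.

If $n=4,5$, put $\omega=e^{\mu w}$. Since $r^ce$ is a $\tilde g$-unit vector, \eqref{claim} gives
$$\frac1{\alpha\mu}\tilde\Delta\omega\le\Big(\tilde\lambda_{\Ric}-\frac\kappa\alpha\,r^{2c-2}\Big)\omega .$$
Here $\frac1{\alpha\mu}=\frac{m-1}{m-2}$ and $1\le r\le C(n)$. So Theorem \ref{AXthm} bounds the $\tilde g$-volume of $\Sigma$, and therefore its $g$-volume.
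\end{proof}

\subsection{Volume growth of intrinsic balls}
\begin{proof}[Proof of Theorem \ref{volume}]
Let $M$ be $\Lambda$-admissible. It has one end by Proposition \ref{oneend}. A ball in the universal cover projects onto the corresponding ball of $M$, so for the volume bound we may assume that $M$ is simply connected. By scaling we may assume $R=1$.

Let $\Omega'$ be the component of $\Omega$ containing $B_1(o)$. Since $M$ has one end, $M\setminus\overline{\Omega'}$ has exactly one unbounded component $E$. Then $D=M\setminus\overline E$ is a bounded connected domain containing $B_1(o)$.

Its boundary is connected. Otherwise, as $D$ and $E$ are connected, some loop would cross a component of $\partial D$ transversally exactly once, which is impossible in a simply connected manifold. Thus $\partial D$ is a single component of $\partial\Omega$, and $|X|\le C(n)$ on it. Propositions \ref{isop} and \ref{area} give $\Vol(B_1(o))\le\Vol(D)\le C(F)$.
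\end{proof}

\section{Blow-up limits and proof of Theorem \ref{flat}}
Let $\cC_n(\Lambda)$ be the class of complete, two-sided \emph{minimal} immersions $M^n\to\bR^{n+1}$ with bounded second fundamental form such that
\begin{equation}\label{star}
\int_M|A|^2\varphi^2\le\int_M|\nabla\varphi|^2+(\Lambda-1)\int_M|\nabla\varphi-AV|^2
\end{equation}
for all smooth compactly supported functions $\varphi$ and tangent vector fields $V$. This class is invariant under dilations. It is closed under smooth pointed limits with a uniform curvature bound.

\subsection{The limiting stability inequality}
\begin{prop}\label{limit}
Let $F_j$ satisfy \eqref{pinch} with a fixed $\Lambda$, and suppose $\osc_{\bS^n}F_j\to0$. If each $F_j$ admits a non-flat, complete, two-sided, stable $F_j$-minimal immersion $X_j:M_j\to\bR^{n+1}$, then $\cC_n(\Lambda)$ has a non-flat element.
\end{prop}
\begin{proof}
On the sphere, $\tr D^2F_j=\Delta_{\bS^n}F_j+nF_j$. So the mean of $F_j$ over $\bS^n$ lies in $[1,\Lambda]$. Along a subsequence, $F_j(z)\to c_0|z|$ locally uniformly, for some $c_0\in[1,\Lambda]$. By convexity, $DF_j(z)\to c_0z$ uniformly on $\bS^n$.

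\emph{Step 1: choice of scale.} For $x\in M_j$ let
$$\rho(x)=\sup\{\rho>0:\ |\nu_j-\nu_j(x)|<\tfrac1{10}\text{ on }B_\rho(x)\}.$$
This function is locally bounded below by positive constants.

If $\rho\le\rho(x)$, a neighbourhood of $x$ containing $B_{\rho/2}(x)$ is the graph of a function $v$ over the disc of radius $\rho/2$ in $T_xM_j$, with $|Dv|\le\frac15$. In adapted coordinates, $v$ is a critical point of $\int F_j(-Dv,1)$. Its first derivatives therefore solve a linear equation in divergence form, with ellipticity depending only on $\Lambda$. The De Giorgi--Nash estimate \cite[Theorem 8.22]{GT} gives
\begin{equation}\label{holder}
[Dv]_{C^{0,\vartheta}}\le C\rho^{-\vartheta}\quad\text{on the disc of radius }\rho/4,
\end{equation}
where $C$ and $\vartheta\in(0,1)$ depend only on $n$ and $\Lambda$. Since $M_j$ is not flat, it follows that $\rho(x)<\infty$ for every $x$.

There is a point $x_j$ with $\rho\ge\rho(x_j)/2$ on $B_{j\rho(x_j)}(x_j)$. Otherwise we could repeatedly pass to a point where this fails, and obtain a Cauchy sequence along which $\rho\to0$. Translate and rescale so that $X_j(x_j)=0$ and $\rho(x_j)=1$. There is then a point $y_j\in\overline{B_1(x_j)}$ with $|\nu_j(y_j)-\nu_j(x_j)|=\frac1{10}$.

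\emph{Step 2: convergence.} By \eqref{holder}, $B_j(x_j)$ is covered by graphical charts of a fixed size. The graph functions and the transition maps are uniformly bounded in $C^{1,\vartheta}$. We apply the compactness theorem for manifolds with such uniform atlases \cite[Section 11.3]{Pet}, together with the Arzel\`a--Ascoli theorem. Along a subsequence we obtain a complete immersion $X:M\to\bR^{n+1}$, and $C^1$ embeddings $\Phi_j$ of an exhaustion of $M$ into $M_j$, such that $X_j\circ\Phi_j\to X$ in $C^1_{\rm loc}$ and $\nu_j\circ\Phi_j\to\nu$. The images of the $\Phi_j$ eventually contain every ball of fixed radius about $x_j$.

Because $DF_j(z)\to c_0z$, the limiting graphs are weak $C^{1,\vartheta}$ solutions of the minimal surface equation. So $M$ is analytic and minimal, and $|A|$ is bounded by interior estimates. The limits of $x_j$ and $y_j$ have different normals, so $M$ is not flat.

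\emph{Step 3: second variation.} We use a form of the second variation that contains no curvature. Consider any two-sided immersion $X$ and a compactly supported $\bR^{n+1}$-valued map $Y$. Let $N(\epsilon)$ be the cross product of the derivatives of $X+\epsilon Y$ along an orthonormal frame $e_i$, oriented so that $N(0)=\nu$. The energy density of $X+\epsilon Y$ is $F(N(\epsilon))$, and
$$N'(0)=(\Div Y)\nu-\omega_Y,\qquad \omega_Y=\sum_i\bangle{\nu,dY(e_i)}e_i .$$
The vector $N''(0)$ is a polynomial in the $dX(e_i)$ and $dY(e_i)$. Since $D^2F_j(z)z=0$, stability of $M_j$ and \eqref{pinch} give
$$0\le\int_{M_j}D^2F_j(\nu_j)(\omega_Y,\omega_Y)+\bangle{DF_j(\nu_j),N''(0)}\le\int_{M_j}\Lambda|\omega_Y|^2+\bangle{DF_j(\nu_j),N''(0)} .$$
By approximation this holds for all $Y$ of class $C^1_c$.

Now take $Y=\varphi\nu+V$ on the limit $M$, and transplant it to $M_j$ by $\Phi_j$. The last integral involves only first derivatives, so it passes to the limit:
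$$0\le c_0\int_M\big(|\omega_Y|^2+\bangle{\nu,N''(0)}\big)+(\Lambda-c_0)\int_M|\omega_Y|^2 .$$
The first integral is the second variation of area along $Y$. Since $M$ is minimal, it equals $\int(|\nabla\varphi|^2-|A|^2\varphi^2)$. Moreover $\omega_Y=\nabla\varphi-AV$. Dividing by $c_0\ge1$ gives \eqref{star}.
\end{proof}

\subsection{Rigidity of the limits}
We use two known results.

\begin{theo}[\cite{dCP,FCS,Pog,CL1,CLMS,Maz,HLW2}]\label{bernstein}
A complete, two-sided, stable minimal immersion $M^n\to\bR^{n+1}$ with $2\le n\le6$ is flat.
\end{theo}

\begin{theo}[Dajczer--Kasioumis--Savas-Halilaj--Vlachos \cite{DKSV}]\label{nullity}
A complete minimal hypersurface of $\bR^{n+1}$ with bounded curvature and $\operatorname{rank}A\le2$ everywhere is a cylinder over a minimal surface.
\end{theo}

Let $M\in\cC_n(\Lambda)$ be non-flat, and let $\ell$ be the maximal rank of $A$. Since $\tr A=0$, we have $\ell\ge2$. By analyticity, the open set $U$ on which $A$ has rank $\ell$ has a complement of measure zero.

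\begin{lemm}\label{fullrank}
If $n\le6$, then $\ell<n$.
\end{lemm}
\begin{proof}
Suppose $\ell=n$. In \eqref{star} take $V=\chi_iA^{-1}\nabla\varphi$, where the functions $\chi_i\in C_c^\infty(U;[0,1])$ increase to $1$ on $U$. The last integral tends to zero. So $M$ is stable, contrary to Theorem \ref{bernstein}.
\end{proof}

\begin{lemm}\label{descend}
If $\bangle{\nu,T_0}\equiv0$ for a constant unit vector $T_0$, then $\cC_{n-1}(\Lambda)$ has a non-flat element.
\end{lemm}
\begin{proof}
The field $T_0$ is tangent, parallel and complete, and it is the gradient of $\bangle{X,T_0}$. Hence $M$ is a cylinder $M'\times\bR$, and $M'$ is not flat. Given $\varphi$ and $V$ on $M'$, multiply both by a cutoff $\chi(\,\cdot\,/R)$ in the $\bR$ variable and insert them in \eqref{star}. Dividing by $R$ and letting $R\to\infty$ gives \eqref{star} on $M'$.
\end{proof}

\begin{lemm}\label{rankthree}
If $n=4$ and $\ell=3$, then some pointed limit of translates of $M$ is non-flat and satisfies $\bangle{\nu,T_0}\equiv0$ for a constant unit vector $T_0$.
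\end{lemm}
\begin{proof}
Fix $x\in U$. Let $T$ be a unit field spanning $\ker A$ near $x$, viewed as a map into $\bR^5$, and put $T_0=T(x)$. By the Codazzi equation, the integral curves of $T$ are straight segments along which $\nu$ is constant. By analyticity and completeness, the same is true of the entire geodesics that extend them.

Choose a small closed $3$-disc $D\subset U$ centred at $x$, with $T_xD\perp T_0$, on which $\nu$ is an embedding. The map $E(y,t)=\exp_y(tT(y))$ from $D\times\bR$ to $M$ satisfies
\begin{equation}\label{E}
X(E(y,t))=X(y)+tT(y),\qquad \nu(E(y,t))=\nu(y).
\end{equation}
The second identity, together with $|\partial_tE|=1$, shows that $dE$ is injective everywhere.

The differential $dT$ maps $T_xD$ into itself, because $dT(v)\perp T_0$ and $\bangle{dT(v),\nu}=-A(v,T_0)=0$. As $T_xD$ has odd dimension, $dT$ has a real eigenvector $v$, which we take of unit length. Its eigenvalue is zero, since $v+t\,dT(v)\ne0$ for all real $t$. At the points $x_t=E(x,t)$, \eqref{E} therefore gives
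$$|A|(x_t)\ge|d\nu_x(v)|>0\qquad\text{for all } t.$$
As $|A|$ is bounded, the pointed immersions $(M,x_t,X-X(x_t))$ converge smoothly along some sequence $t\to\infty$. The limit $M_\infty$ is not flat.

Choose $\rho>0$ with $\rho\sup|A|<\min_{y\in\partial D}|\nu(y)-\nu(x)|$. Every curve of length less than $\rho$ starting at $x_t$ lifts through the local diffeomorphism $E$. Indeed, by \eqref{E} the $D$-component of the lift cannot reach $\partial D$, and the $\bR$-component stays bounded. Thus $B_\rho(x_t)\subset E(D\times\bR)$.

On $E(D\times\bR)$ the function $\bangle{X,\nu}$ is bounded, because $\bangle{T(y),\nu(y)}=0$. On $B_\rho(x_t)$ we have $|X-X(x)-tT_0|\le\rho$. Hence $t|\bangle{T_0,\nu}|\le C$ on $B_\rho(x_t)$, with $C$ independent of $t$. So $\bangle{T_0,\nu}$ vanishes on an open subset of $M_\infty$, and then everywhere by analyticity.
\end{proof}

\begin{prop}\label{rigid}
There is $\Lambda_6>1$ such that, under \eqref{range2}, every element of $\cC_n(\Lambda)$ is flat.
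\end{prop}
\begin{proof}
\textbf{Case $n\le4$.} Suppose $M\in\cC_n(\Lambda)$ is not flat. By Lemma \ref{fullrank}, $2\le\ell<n$, which is impossible for $n=2$. For $n=3,4$, either $\ell=2$ or $(n,\ell)=(4,3)$. Theorem \ref{nullity} or Lemma \ref{rankthree}, followed by Lemma \ref{descend}, then gives a non-flat element of $\cC_{n-1}(\Lambda)$. Induction on $n$ completes this case.

\textbf{Case $n=5$.} Suppose $M\in\cC_5(\Lambda)$ is not flat, so that $\ell\le4$. Taking $V=0$ in \eqref{star} gives
\begin{equation}\label{delta}
\int_M|A|^2\varphi^2\le\tfrac{11}{10}\int_M|\nabla\varphi|^2 .
\end{equation}
Thus $M$ is $\frac{11}{10}$-admissible for the area integrand, and Section 5 gives $\Vol(B_R(o))\le CR^5$. We finish with the argument of \cite{SSY}, using the degeneracy of $A$ to improve the Kato inequality.

At a point of $U$, diagonalize $A$ so that $\kappa_j=0$ for $j>\ell$. The tensor $A_{ijk}=\nabla_kA_{ij}$ is symmetric and trace-free. Also $A_{jji}=0$ for $j>\ell$, since $(\nabla A)(T,T)=0$ for every local section $T$ of $\ker A$. Hence $A_{iii}^2\le3\sum_{j\ne i}A_{jji}^2$ for each $i$, and
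$$|\nabla A|^2\ge\sum_{i,j}A_{jji}^2+2\sum_{i\ne j}A_{jji}^2\ge\tfrac32\sum_{i,j}A_{jji}^2\ge\tfrac32|\nabla|A||^2 .$$
By continuity, the resulting inequality holds wherever $A\ne0$.

Put $v=|A|^\gamma$ with $\gamma=1.51$. Simons' identity $\frac12\Delta|A|^2=|\nabla A|^2-|A|^4$ now gives, in the weak sense,
$$v\Delta v\ge\big(1-\tfrac1{2\gamma}\big)|\nabla v|^2-\gamma|A|^2v^2 .$$
Multiply by $\varphi^2$, integrate, and apply \eqref{delta} to $v\varphi$. The result is
$$\Big(2-\frac1{2\gamma}-\frac{11\gamma}{10}\Big)\int\varphi^2|\nabla v|^2\le C\int\big(v^2|\nabla\varphi|^2+v|\varphi||\nabla v||\nabla\varphi|\big).$$
The coefficient on the left exceeds $0.007$. Young's inequality and \eqref{delta} therefore yield $\int|A|^2v^2\varphi^2\le C\int v^2|\nabla\varphi|^2$. Replacing $\varphi\ge0$ by $\varphi^{\gamma+1}$ and using H\"older's inequality, we get
$$\int_M|A|^{2\gamma+2}\varphi^{2\gamma+2}\le C\int_M|\nabla\varphi|^{2\gamma+2}.$$
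Since $2\gamma+2>5$, distance cutoffs and the volume bound give $A\equiv0$, a contradiction.

\textbf{Case $n=6$.} If no $\Lambda_6$ works, there are non-flat $M_j\in\cC_6(1+1/j)$. Rescale so that $\sup|A_j|=1$, and choose base points where $|A_j|\ge\frac12$. A smooth pointed limit is complete, two-sided, minimal, stable and non-flat. This contradicts Theorem \ref{bernstein}.
\end{proof}

\subsection{Flatness}
\begin{proof}[Proof of Theorem \ref{flat}]
If no $\sigma$ works, Proposition \ref{limit} produces a non-flat element of $\cC_n(\Lambda)$. This contradicts Proposition \ref{rigid}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Suppose \eqref{pinch} holds with $\Lambda=1+\epsilon$. The map $z\mapsto DF(z)-z$ on $\bS^n$ has derivative of norm at most $\epsilon$. So it stays within $\pi\epsilon$ of a constant vector $v_0$. By Euler's identity, the integrand $\bar F(z)=F(z)-\bangle{v_0,z}$ satisfies $|\bar F-1|\le\pi\epsilon$ on $\bS^n$. It has the same Hessian as $F$, and hence the same stable critical points. For small $\epsilon$, Theorem \ref{flat} applies to $\bar F$ with $\Lambda=\min\{\frac{11}{10},\Lambda_6\}$.
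\end{proof}

\section{Failure of volume growth for general integrands}
\begin{proof}[Proof of Proposition \ref{example}]
By Mooney--Yang \cite[Theorem 1.1 and Lemma 2.1]{MY}, there are an analytic elliptic integrand $F$ on $\bR^{n-1}\times\bR^2$ and an $F$-minimal hypersurface
$$\{(x,y):|y|=\psi(|x|)\},$$
where $\psi$ is smooth, even and convex, with $\psi(0)=1$, $\psi(t)>|t|$ and $|\psi'|<1$. Its universal cover is the complete, two-sided immersion
$$X:\bR^{n-1}\times\bR\to\bR^{n+1},\qquad X(x,\theta)=\big(x,\ \psi(|x|)\cos\theta,\ \psi(|x|)\sin\theta\big).$$

Dilations preserve $F$-minimality, so $\bangle{X,\nu}$ is a Jacobi field. It vanishes nowhere, because $\psi(t)-t\psi'(t)>0$. Hence $X$ is stable.

Every point with $|x|\le R$ and $|\theta|\le R$ is within distance $3R$ of $o=(0,0)$: travel first along $\{x=0\}$ and then radially. The volume element is at least $|x|\,dx\,d\theta$. Therefore $\Vol(B_{3R}(o))\ge cR^{n+1}$.
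\end{proof}

\end{document}
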